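\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\cone}{\mathrm{cone}}
\newcommand{\Spec}{\mathrm{Spec}}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Qch}{\mathsf{Qch}}
\newcommand{\Dqc}{D_{\mathrm{qc}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\MMM}{\mathfrak{m}}
\newcommand{\NNN}{\mathfrak{n}}
\newcommand{\QQQ}{\mathfrak{q}}
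\newcommand{\GGGG}{\mathfrak{g}}
\newcommand{\ccc}{\mathcal{C}}
\newcommand{\ddd}{\mathcal{D}}
\newcommand{\eee}{\mathcal{E}}
\newcommand{\sss}{\mathcal{S}}
\newcommand{\ttt}{\mathcal{T}}
\newcommand{\uuu}{\mathcal{U}}
\newcommand{\vvv}{\mathcal{V}}

\title{On compact generation of deformed categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine over which Artin local rings compact generation survives all deformations. In positive residue characteristic it always does, for arbitrary presentable linear categories. Over every Artin local ring of residue characteristic zero which is not a field, we deform a Grothendieck category of global dimension three with compactly generated derived category into one whose derived category has no non-zero compact object. We also prove that, in every characteristic, all deformations of the derived category of a quasi-compact quasi-separated algebraic space have a compact generator.
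\end{abstract}

\maketitle

\section{Introduction}

The derived category of a quasi-compact separated scheme is compactly generated by a theorem of Neeman \cite{neeman}, which was extended to the quasi-separated case by Bondal and Van den Bergh \cite{BV}. In \cite{LV2}, Lowen and Van den Bergh proved that this property persists under non-commutative deformation: if $X$ is a quasi-compact separated scheme over a field $k$, then every flat deformation of $\Qch(X)$ over a finite dimensional commutative local $k$-algebra has a compactly generated derived category. Their proof glues local generators, and it uses the commutativity of $X$ to replace obstructed Koszul complexes by Chevalley-Eilenberg complexes.

It is natural to ask whether any geometry is needed here, that is, whether compact generation is simply invariant under infinitesimal deformation. We show that the answer depends exactly on the characteristic. By an \emph{$R$-linear category} we mean a presentable stable $\infty$-category $\ttt$ tensored over $D(R)$. We view it as a deformation of the category $\ttt_k$ of $k$-modules in $\ttt$.

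\begin{theorem}\label{mainintro}
Let $R$ be a commutative Artin local ring with residue field $k$, and suppose $R \neq k$. The following are equivalent:
\begin{enumerate}
\item The characteristic of $k$ is positive.
\item Every $R$-linear category $\ttt$ for which $\ttt_k$ is compactly generated is itself compactly generated.
\item Let $\ccc$ be any $k$-linear Grothendieck category in which products have finite cohomological dimension. If $D(\ccc)$ is compactly generated, then so is $D(\ddd)$ for every flat $R$-deformation $\ddd$ of $\ccc$.
\end{enumerate}
\end{theorem}

The implication (1)$\Rightarrow$(2) holds for every nilpotent extension $R$ of a commutative $\mathbb{F}_p$-algebra, and needs no finiteness or boundedness condition (see Theorem \ref{thmp}). Its proof is based upon the fact that Tate's divided power resolution of $k$ can be exhausted by dg algebras which are perfect over $R$.

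The converse follows from explicit counterexamples (see Theorem \ref{thmcounter}). These also show that the condition on products in (3) cannot be omitted.

\begin{theorem}\label{counterintro}
Let $R$ be a commutative Artin local ring with residue field $k$, and suppose $R \neq k$. There is a locally finite $k$-linear Grothendieck category $\ccc$ with a flat $R$-deformation $\ddd$ such that $D(\ccc)$ is compactly generated and non-zero, while $D(\ddd)$ has no non-zero compact object. If $k$ has characteristic zero, $\ccc$ can be taken of global dimension three.
\end{theorem}

The number three is optimal (see Corollary \ref{cordimtwo}). So in characteristic zero some input like the commutativity used in \cite{LV2} is unavoidable. With this input, we obtain the following (see Theorem \ref{thmspace} and Corollary \ref{corscheme}).

\begin{theorem}\label{spaceintro}
Let $R$ be a commutative Artin local ring with residue field $k$ and let $X$ be a quasi-compact quasi-separated algebraic space over $k$. Every $R$-linear category $\ttt$ with $\ttt_k \cong \Dqc(X)$ has a compact generator.
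\end{theorem}

This contains the theorem of \cite{LV2}. It removes separatedness, allows algebraic spaces and bases of mixed characteristic, and applies to deformations of the derived category which are not given as deformations of an abelian category. One case is left open by our results: we do not know whether (2) holds in characteristic zero when $\ttt_k$ has a \emph{single} compact generator. The counterexamples have countably many.

Let us comment on other work. The obstructions to lifting generators underlie the curvature problem, see Keller and Lowen \cite{KL}. For deformations over $k[[t]]$, and a generator whose self-extensions vanish in large degrees, they were overcome by Lowen and Van den Bergh \cite{LV3} and by Blanc, Katzarkov and Pandit \cite{BKP}. These arguments use the regularity of $k[[t]]$. Over Artin rings, Lurie \cite[\S 16.6]{SAG} treats categories with compact generators having no self-extensions in degrees $\geq 2$, and twisted schemes are covered by To\"en \cite{toen}. Recently Kurama \cite{kurama} showed that the compactly generated deformations of $\Dqc(X)$ form a deformation functor when $X$ is smooth and proper with $H^0(X, \wedge^2 T_X) = 0$. The formal arguments in \S\ref{parcompact} adapt ideas of Mathew \cite{mathew} and Efimov \cite{efimov}, and in \S\ref{parkoszul} we use the Chevalley-Eilenberg complexes of \cite{LV2}.

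\section{Deformations of linear categories}\label{parlinear}

In this section we collect the formal tools for lifting compact generators, and we relate abelian deformations to deformations of derived categories. We fix a commutative ring $R$ and an ideal $I$ with $I^{\nu} = 0$, and put $k = R/I$. Complexes are graded cohomologically, tensor products are derived, and $\Hom$ denotes morphisms in the homotopy category. A collection of objects \emph{generates} a category if no proper localizing subcategory contains it.

\subsection{Base change}

Let $\ttt$ be an $R$-linear category. A dg $R$-algebra $B$ defines an algebra in $D(R)$, and we write $\ttt_B$ for the $R$-linear category of left $B$-modules in $\ttt$. For a morphism $B \lra B'$, the restriction $\ttt_{B'} \lra \ttt_B$ is conservative and preserves limits and colimits; we suppress it from the notation. Its left adjoint $B' \otimes_B -$ therefore takes a collection of compact generators to a collection of compact generators. If $B$ is perfect over $R$, then the restriction $\ttt_B \lra \ttt$ preserves compact objects, since its right adjoint $B^{\vee} \otimes_R -$ preserves colimits.

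\begin{definition}
A \emph{thickening} of $k$ is a dg $R$-algebra $B$ with a morphism $B \lra k$, such that $H^{\ast}(B)$ is bounded and concentrated in degrees $\leq 0$, and $R \lra H^0(B)$ is surjective. A \emph{lift} of $G \in \ttt_k$ to $B$ is an object $Y \in \ttt_B$ with $k \otimes_B Y \cong G$.
\end{definition}

The next lemma is a form of Nakayama's lemma, compare \cite[\S 5]{DL}.

\begin{lemma}\label{lemnak}
Let $B$ be a thickening and $Y \in \ttt_B$. Then $Y$ is a finite extension of objects of $\ttt_k$. Moreover $Y$ is zero (resp. compact) if and only if $k \otimes_B Y$ is.
\end{lemma}

\begin{proof}
The bimodule $B$ is a finite extension of the bimodules
$$M = (I^jH^i(B)/I^{j+1}H^i(B))[-i],$$
which are restricted from $k$-bimodules. So the identity of $\ttt_B$ is a finite extension of the functors $Z \longmapsto M \otimes_k (k \otimes_B Z)$. These preserve colimits and factor through $\ttt_k$. All claims follow, the last one by adjunction.
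\end{proof}

\begin{proposition}\label{proplift}
Let $\GGGG$ be a collection of compact generators of $\ttt_k$. Suppose every $G \in \GGGG$ has a lift $Y_G$ to some thickening which is perfect over $R$. Then the $Y_G$ are compact generators of $\ttt$.
\end{proposition}

\begin{proof}
If $B$ is the thickening in question, $Y_G$ is compact in $\ttt_B$ by Lemma \ref{lemnak}, hence in $\ttt$. The localizing subcategory of $\ttt$ generated by the $Y_G$ contains each $G \cong k \otimes_B Y_G$. So it contains all objects of $\ttt_k$, and equals $\ttt$ by Lemma \ref{lemnak}.
\end{proof}

\subsection{Compact morphisms}\label{parcompact}

For a filtered system $Z = (Z_{\beta})$ in $\ttt$ with colimit zero, consider the cohomological functor $F_Z = \colim_{\beta} \Hom(-, Z_{\beta})$. A morphism is called \emph{compact} if it is annihilated by all such functors. The compact morphisms form an ideal which is stable under shifts. For any filtered system $(W_{\beta})$ with colimit $W$, the cones of $W_{\beta} \lra W$ have colimit zero. It follows that an object is compact if and only if all $F_Z$ vanish on it. It also follows that the composition of a compact morphism $X' \lra X$ with any morphism $X \lra W$ factors through some $W_{\beta}$.

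The proof of the next lemma shows that $\ttt$ is dualizable, using that $R \lra k$ is descendable in the sense of \cite{mathew}. The two propositions after it are then versions of results of Efimov on filtered colimits and extensions of dualizable categories \cite{efimov}. We include direct proofs.

\begin{lemma}\label{lemenough}
Suppose $\ttt_k$ is compactly generated. Let $\Phi$ be a colimit preserving functor from $\ttt$ to a presentable stable category, and let $G$ be a compact object of the latter. Then every morphism $G \lra \Phi(X)$ factors through $\Phi(f)$ for some compact morphism $f: X' \lra X$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the poset of non-empty subsets of $\{1, \dots, \nu\}$. The tensor powers $k^{\otimes S}$ over $R$, for $S \in \Delta$, form a diagram of algebras. Let $\sss$ be the category of modules over this diagram in $\mathrm{Fun}(\Delta, \ttt)$. The evaluation functors $\sss \lra \ttt_{k^{\otimes S}}$ preserve limits and colimits and are jointly conservative. Their targets are compactly generated, since $k$ maps to $k^{\otimes S}$. Hence $\sss$ is compactly generated.

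The functors $u: \ttt \lra \sss: X \longmapsto (k^{\otimes S} \otimes_R X)_S$ and $v = \lim_{\Delta}: \sss \lra \ttt$ preserve colimits, and $vu = \cone(I^{\otimes \nu} \lra R) \otimes_R -$. The morphism $I^{\otimes \nu} \lra R$ is determined by its effect on $H^0$, so it is zero. Thus the natural transformation $1 \lra vu$ has a retraction $\rho$.

Write $uX = \colim_i S_i$ as a filtered colimit of compact objects, and let $f_i$ be the composition $vS_i \lra vuX \lra X$. If $(Z_{\beta})$ has colimit zero and $X \lra Z_{\beta}$ is given, then $S_i \lra uX \lra uZ_{\gamma}$ is zero for large $\gamma$. Applying $v$ and $\rho$, we see that $f_i$ is compact. Finally, $G \lra \Phi(X) \lra \Phi(vuX)$ factors through some $\Phi(vS_i)$, so $G \lra \Phi(X)$ factors through $\Phi(f_i)$.
\end{proof}

\begin{proposition}\label{propcont}
Suppose $\ttt_k$ is compactly generated and $k \cong \colim_{\beta} B_{\beta}$ is a filtered colimit of thickenings. Then every compact $G \in \ttt_k$ lifts to some $B_{\beta}$.
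\end{proposition}

\begin{proof}
The bar construction shows that $G \cong \colim_{\beta} k \otimes_{B_{\beta}} G$. So for some $B = B_{\alpha}$ the counit $r: k \otimes_B G \lra G$ has a section. The category $(\ttt_B)_k = \ttt_{k \otimes_R B}$ is compactly generated, so Lemma \ref{lemenough} applies to $\ttt_B$. We obtain a compact morphism $f: X \lra G$ in $\ttt_B$ and a morphism $s: G \lra k \otimes_B X$ in $\ttt_k$ with $r (k \otimes_B f) s = 1$. Thus $e = s r (k \otimes_B f)$ is an idempotent of $k \otimes_B X$ with image $G$. It is adjoint to
$$sf: X \lra k \otimes_B X = \colim_{\beta \geq \alpha} B_{\beta} \otimes_B X.$$
As $f$ is compact, $sf$ factors through some $B_{\beta} \otimes_B X$. By adjunction, this object has an endomorphism $e'$ in $\ttt_{B_{\beta}}$ with $k \otimes_{B_{\beta}} e' = e$. The mapping telescope of $e'$ lifts the mapping telescope of $e$, which is $G$.
\end{proof}

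\begin{proposition}\label{propglue}
Suppose $\ttt_k$ is compactly generated. Let $\ttt' \subseteq \ttt$ be a localizing subcategory generated by compact objects of $\ttt$, with quotient functor $q: \ttt \lra \ttt/\ttt'$. For every compact $E \in \ttt/\ttt'$ there is a compact $W \in \ttt$ with $qW \cong E \oplus E[1]$.
\end{proposition}

\begin{proof}
Let $j$ be the fully faithful right adjoint of $q$. Applying Lemma \ref{lemenough} twice, we find compact morphisms $f: X_1 \lra jE$ and $g: X_2 \lra X_1$, and a morphism $s: E \lra qX_2$ with $q(fg)s = 1$. The cone $N$ of $X_2 \lra jqX_2$ lies in $\ttt'$, so it is a filtered colimit of compact objects lying in $\ttt'$. Since $f$ is compact, the composition of $j(s)f: X_1 \lra jqX_2$ with $jqX_2 \lra N$ factors through such an object $C$. Let $a: X_0 \lra X_1$ be the fibre of $X_1 \lra C$. Then $j(s)fa$ lifts to a morphism $b: X_0 \lra X_2$. Put $W = \cone(a - gb)$.

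Every $F_Z$ inverts $a$ and annihilates $gb$, and the same holds for their shifts. So $W$ is compact. Further $q(a)$ is invertible, and $e = q(gb)q(a)^{-1} = q(g)sq(f)$ is an idempotent with image $E$. Hence $qW \cong \cone(1-e) \cong E \oplus E[1]$.
\end{proof}

\subsection{Abelian deformations}

Let $R$ be Artin local with residue field $k$ and let $\ccc$ be a $k$-linear Grothendieck category. By \cite{LV1}, a flat $R$-deformation of $\ccc$ amounts to an $R$-linear Grothendieck category $\ddd$ with an equivalence between $\ccc$ and the subcategory of objects annihilated by the maximal ideal, such that $\Hom_R(-,E)$ is exact on finitely generated $R$-modules for every injective $E \in \ddd$. The category $D(\ddd)$ is $R$-linear.

We say that products in $\ccc$ have \emph{finite cohomological dimension} if there is an $n$ such that the derived functors $R^i\prod$ vanish for $i > n$. This holds, for instance, if $\ccc$ has finite global dimension. It implies that $D(\ccc)$ is left complete \cite[Proposition 8.14]{antieau}.

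\begin{proposition}\label{propabelian}
If products in $\ccc$ have finite cohomological dimension, then we have $D(\ddd)_k \cong D(\ccc)$.
\end{proposition}

\begin{proof}
The category $\eee = D(\ddd)_k$ has a right complete t-structure with heart $\ccc$, for which restriction to $D(\ddd)$ is t-exact. For $E \in \ddd$ injective, flatness says that the coinduced object $E_k = \RHom_R(k,E)$ lies in $\ccc$. By adjunction, $\Hom_{\eee}(M, E_k[i]) = \Ext^i_{\ddd}(M,E) = 0$ for $M \in \ccc$ and $i > 0$. Every injective of $\ccc$ is a summand of some $E_k$. So the dual of \cite[Proposition 1.3.3.7]{HA} gives a t-exact equivalence $D^+(\ccc) \cong \eee^+$ (compare \cite[Theorem 5.2.2]{GLV}).

Since restriction preserves products, the derived product of a family in $\ccc$ is the same whether it is computed in $\ccc$ or in $\ddd$. Every object of $\ddd$ is an extension of $\nu$ objects of $\ccc$. Hence products in $\ddd$ have finite cohomological dimension, and $D(\ddd)$ is left complete. So is $\eee$, because restriction is t-exact, conservative and preserves limits. Thus $\eee$ and $D(\ccc)$ are both the left completion of $D^+(\ccc)$.
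\end{proof}

\section{Lifting along divided power resolutions}

In this section we treat positive characteristic. As in \S\ref{parlinear}, $R$ is a commutative ring and $k$ is its quotient by a nilpotent ideal.

\begin{proposition}\label{proptate}
Suppose $pk = 0$ for a prime $p$. Then $k$ is a filtered colimit of thickenings which are perfect over $R$.
\end{proposition}

\begin{proof}
We use Tate's procedure \cite{tate} for killing cycles in a strictly graded commutative dg ring. One adjoins exterior variables in odd degrees, and divided power variables in even degrees with $d(x^{(i)}) = d(x)x^{(i-1)}$.

Starting from a polynomial ring over $\Z$, we first obtain a quasi-isomorphism $\tilde{R} \lra R$ with $\tilde{R}$ torsion free and concentrated in degrees $\leq 0$. We identify $D(R)$ with $D(\tilde{R})$ as a symmetric monoidal $\infty$-category. The dg algebra $B_0 = \tilde{R}/p\tilde{R}$ is perfect over $\tilde{R}$ and maps onto $k$. Next we adjoin a set $T$ of variables of negative degree to obtain a quasi-isomorphism $B_0\langle T \rangle \lra k$.

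For a finite subset $S \subseteq T$ and $m \geq 1$, let $B_{S,m}$ be the $B_0$-span of the monomials in $S$ in which all divided power exponents are $< p^m$. We have $x^{(i)}x^{(j)} = \binom{i+j}{i}x^{(i+j)}$, and the binomial coefficient is divisible by $p$ if $i, j < p^m \leq i+j$. As $p = 0$ in $B_0$, it follows that $B_{S,m}$ is a subalgebra. It is a dg subalgebra as soon as it contains $d(x)$ for all $x \in S$. Now $d(x)$ involves finitely many variables, all of degree closer to zero than $x$. So every finite subset of $T$ lies in an $S$ for which this condition holds for all large $m$. Hence the $B_{S,m}$ which are dg subalgebras form a directed system with union $B_0\langle T \rangle$.

Filtering by the degree of the monomials, we see that each of them is a finite extension of shifts of $B_0$. It is therefore perfect over $R$, and in particular has bounded cohomology. Its $H^0$ is a quotient of $R$, so it is a thickening.
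\end{proof}

\begin{theorem}\label{thmp}
Suppose $pk = 0$ for a prime $p$, and let $\ttt$ be an $R$-linear category. Then $\ttt$ is compactly generated if and only if $\ttt_k$ is, and $\ttt$ has a single compact generator if and only if $\ttt_k$ has one.
\end{theorem}

\begin{proof}
The functor $k \otimes_R -$ takes compact generators of $\ttt$ to compact generators of $\ttt_k$. For the converse, combine Propositions \ref{proptate}, \ref{propcont} and \ref{proplift}.
\end{proof}

\begin{example}
For an algebraic stack $X$ which is flat over $R$, we have $\Dqc(X)_k \cong \Dqc(X_k)$, as one sees on a smooth affine hypercover. So if $pk = 0$, then $\Dqc(X)$ is compactly generated if and only if $\Dqc(X_k)$ is, without any condition on stabilizers.
\end{example}

\section{Deformations without compact objects}

In this section we construct the counterexamples. Let $(R, \MMM)$ be Artin local with residue field $k$ and $\MMM \neq 0$, and let $(P, \partial)$ be the minimal free resolution of $k$, with $P_0 = R$. We fix $\ell \in \{2, \infty\}$, \emph{allowing $\ell = 2$ only if $k$ has characteristic zero}. Let $P_{\leq \ell}$ be the subcomplex with terms $P_j$ for $j \leq \ell$.

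\subsection{An auxiliary result}

The characteristic enters through a trace computation with the operators of Eisenbud \cite{eisenbud}.

\begin{proposition}\label{propsplit}
Let $N$ be a perfect complex over $R$. If $N \lra P_{\leq \ell} \otimes_R N$ is a split monomorphism in $D(R)$, then $N = 0$.
\end{proposition}

\begin{proof}
We may assume that $N$ is a bounded complex of finite free modules whose differential $d$ has entries in $\MMM$.

Let $\ell = \infty$ and suppose $N \neq 0$. The socle of the leftmost non-zero term of $N$ consists of cycles, and it injects into $H^{\ast}(N)$. It lies in $\MMM N$, so it vanishes in $H^{\ast}(k \otimes_R N)$. Hence the morphism does not split.

Let $\ell = 2$. A retraction is represented by a chain map, whose restriction to $N$ is an isomorphism by minimality. So we may assume that this restriction is the identity. We obtain a chain map $P_{\leq 2} \lra \Hom^{\bullet}_R(N,N)$ sending $1$ to the identity.

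By Cohen's theorem $R = S/J$ with $(S, \QQQ)$ regular local and $0 \neq J \subseteq \QQQ^2$. Let $x_1, \dots, x_n$ be minimal generators of $\QQQ$, and choose $e_i \in P_1$ with $\partial e_i = x_i$. Take $f \in J \setminus \QQQ J$ and write $f = \sum r_ix_i$ with $r_i \in \QQQ$. Then $\sum r_ie_i = \partial e$ for some $e \in P_2$. The images $h_i$ and $s$ of $e_i$ and $e$ satisfy
$$dh_i + h_id = x_i, \qquad ds - sd = \sum r_ih_i.$$
Lift $d$, $h_i$ and $s$ to matrices over $S$. These equations now hold modulo $J$. Since the $r_i$ and the entries of $d$ lie in $\QQQ$, we get
$$d^2s - sd^2 = d(ds - sd) + (ds - sd)d \equiv \sum r_i(dh_i + h_id) \equiv f \cdot 1 \pmod{\QQQ J}.$$
Taking the ordinary trace gives $\mathrm{rank}(N) f \in \QQQ J$, where $\mathrm{rank}(N)$ is the sum of the ranks of the terms. As $J/\QQQ J$ is a vector space in characteristic zero, $N = 0$.
\end{proof}

\subsection{The deformation}

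Choose a basis of each $P_j$. Let $\Lambda$ be the $\Z$-graded $R$-algebra generated by the following \emph{letters}, for all integers $j$ with $1 \leq j \leq \ell$: a letter $y_j$ of weight $-1$, and a letter $a_e$ of weight $j$ for every basis element $e$ of $P_j$. We extend the notation $a_e$ linearly to all $e \in P_j$, and put $a_r = r$ for $r \in P_0 = R$. The relations are
\begin{equation}\label{eqrel}
y_jy_{j+1} = 0, \qquad y_ja_e = a_{\partial e} \quad (e \in P_j).
\end{equation}
They say that for a graded $\Lambda$-module $M$ and $n \in \Z$, we have a complex
\begin{equation}\label{eqY}
Y_n(M) = (\cdots \lra M_{n+2} \xrightarrow{\ y_2\ } M_{n+1} \xrightarrow{\ y_1\ } M_n)
\end{equation}
of length $\ell$, and a chain map $P_{\leq \ell} \otimes_R M_n \lra Y_n(M): e \otimes m \longmapsto a_em$ which extends the identity of $M_n$.

Let $\ddd$ be the category of graded $\Lambda$-modules in which every element is annihilated by all but finitely many words in the letters. It is closed under subquotients and direct sums, so it is a Grothendieck category. It is locally finite, and its simple objects are the modules $k_n$ consisting of $k$ in weight $n$. Let $\ccc \subseteq \ddd$ consist of the modules annihilated by $\MMM$.

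Call a word \emph{reduced} if it contains no left hand side of \eqref{eqrel}.

\begin{lemma}\label{lembasis}
The reduced words form an $R$-basis of $\Lambda$. Each of them occurs in the expansion of only finitely many words.
\end{lemma}

\begin{proof}
The rules \eqref{eqrel} shorten words. The only overlaps are $y_jy_{j+1}y_{j+2}$ and $y_jy_{j+1}a_e$, and both reduce to zero in both ways since $\partial^2 = 0$. So the first claim follows from the diamond lemma \cite{bergman}. A given word arises from only finitely many words by one reduction step. Each step contributes a factor in $\MMM$, which is nilpotent. This proves the second claim.
\end{proof}

For a graded $R$-module $V$, let $C(V)$ be the graded module of $R$-linear maps $\varphi: \Lambda \lra V$ which vanish on all but finitely many words, with $(\lambda\varphi)(\mu) = \varphi(\mu\lambda)$. Then $C(V) \in \ddd$, and $C$ is right adjoint to the forgetful functor. By Lemma \ref{lembasis},
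\begin{equation}\label{eqcofree}
C(V) = \bigoplus_{b \text{ reduced}} b^{\ast}V
\end{equation}
is a direct sum of copies of $V$ with shifted weights. In particular, $C$ is exact and preserves direct sums.

\begin{proposition}\label{propflat}
The category $\ddd$ is a flat $R$-deformation of $\ccc$.
\end{proposition}

\begin{proof}
Every injective of $\ddd$ is a summand of $C(V)$ for some injective $V$. By \eqref{eqcofree} it is injective as an $R$-module, since $R$ is noetherian.
\end{proof}

\subsection{Compact objects}

\begin{proposition}\label{propcg}
The category $D(\ccc)$ is compactly generated by the objects $k_n$. If $\ell = 2$, then $\ccc$ has global dimension at most three.
\end{proposition}

\begin{proof}
Modulo $\MMM$, the relations \eqref{eqrel} are monomial. They take the form $\alpha^+\alpha = 0$, where the \emph{successor} $\alpha^+$ of a letter $\alpha$ is given by $a_e^+ = y_j$ for $e \in P_j$ and $y_{j+1}^+ = y_j$. The letter $y_1$ has no successor, and every chain $\alpha, \alpha^+, \alpha^{++}, \dots$ ends in $y_1$ after finitely many steps. For $M \in \ccc$, consider the finite complex
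$$\Omega_{\alpha}(M) = (M \xrightarrow{\ \alpha^+\ } M \xrightarrow{\ \alpha^{++}\ } \cdots \xrightarrow{\ y_1\ } M)$$
starting in degree $1$ (a single term if $\alpha = y_1$). Put
$$\Omega(M) = \Bigl(M \xrightarrow{\ (\alpha)_{\alpha}\ } \bigoplus_{\alpha} \Omega_{\alpha}(M)\Bigr),$$
with the first term in degree $0$ and with weights shifted so that all maps are homogeneous. This is an exact functor of $M$, and $H^0(\Omega(M)) = \bigoplus_n \Hom(k_n, M)$.

Let $M = C(V)$ for a graded $k$-vector space $V$. A letter $\alpha$ sends $(b\alpha)^{\ast}$ to $b^{\ast}$, and annihilates $b^{\ast}$ if $b$ does not end in $\alpha$. So the image of $\alpha$ is the kernel of $\alpha^+$, the letter $y_1$ is surjective, and the image of $(\alpha)_{\alpha}$ is the direct sum of the images of the $\alpha$. Thus $\Omega(M)$ is exact in positive degrees. Every injective of $\ccc$ is a summand of such an $M$, so $\Omega$ computes $\bigoplus_n \Ext^{\ast}_{\ccc}(k_n, -)$. For $\ell = 2$ it is concentrated in degrees $\leq 3$. Minimal injective resolutions then have length at most three.

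Now let $J$ be an acyclic complex of injectives in $\ccc$. The map from the complex $\bigoplus_n \Hom(k_n, J)$ to the direct sum totalization of $\Omega(J)$ is a quasi-isomorphism. Indeed, the augmented complexes $\Omega(J^q)$ are exact, so a cycle in the cone can be removed by descending induction on its highest $\Omega$-degree. The totalization is acyclic, being an extension of $J$ by a direct sum of finite extensions of shifts of $J$. Hence every $\Hom(k_n, J)$ is acyclic.

By \cite[Lemma 2.1, Proposition 2.3]{krause}, the homotopy category of complexes of injectives in a locally noetherian Grothendieck category is compactly generated by the injective resolutions of the noetherian objects $M$, and these corepresent the functors $H^0\Hom(M,-)$. In $\ccc$, the resolutions of the $k_n$ suffice as generators. We conclude that $J$ is contractible. So this homotopy category is equivalent to $D(\ccc)$.
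\end{proof}

\begin{theorem}\label{thmcounter}
The category $D(\ccc)$ is compactly generated, but $D(\ddd)$ has no non-zero compact object.
\end{theorem}

\begin{proof}
The first claim is Proposition \ref{propcg}. Let $N$ be a complex in $\ddd$ which is compact and non-zero in $D(\ddd)$. The forgetful functor from $D(\ddd)$ to the derived category of graded $R$-modules has the right adjoint $C$, which preserves direct sums. So it preserves compact objects. Hence all $N_n$ are perfect over $R$, and all but finitely many are acyclic.

Let $n$ be maximal such that $N_n$ is not acyclic. Then the inclusion of $N_n$ into the direct sum totalization of the complex $Y_n(N)$ of \eqref{eqY} is a quasi-isomorphism. This inclusion factors through $P_{\leq \ell} \otimes_R N_n$. So $N_n \lra P_{\leq \ell} \otimes_R N_n$ splits in $D(R)$, contradicting Proposition \ref{propsplit}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{mainintro} and \ref{counterintro}]
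Theorem \ref{counterintro} follows from Propositions \ref{propflat} and \ref{propcg} and Theorem \ref{thmcounter}. For $\ell = 2$ the global dimension is exactly three, by Corollary \ref{cordimtwo} below. In Theorem \ref{mainintro}, (1) implies (2) by Theorem \ref{thmp}, and (2) implies (3) by Proposition \ref{propabelian}. In characteristic zero, the example with $\ell = 2$ violates (3).
\end{proof}

\section{Deformations of algebraic spaces}

In this section we obtain the positive results which remain valid in characteristic zero. Let $(R,\MMM)$ be Artin local with residue field $k$, and let $\ttt$ be an $R$-linear category.

\subsection{Bounded objects}\label{parbounded}

Call $G \in \ttt_k$ \emph{right bounded} if, as an object of $\ttt$, it lies in a full subcategory $\vvv \subseteq \ttt$ which is closed under colimits and extensions and satisfies $\bigcap_m \vvv[m] = 0$.

Suppose $\ttt_k$ has a collection $\GGGG$ of compact generators for which there is an $r$ with
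\begin{equation}\label{eqtame}
\Ext^i(G,G') = 0 \quad \text{for all } i \geq r \text{ and all } G, G' \in \GGGG.
\end{equation}
Let $\uuu \subseteq \ttt_k$ be the closure of $\GGGG$ under colimits and extensions. Then \eqref{eqtame} holds for all $G' \in \uuu$, so $\bigcap_m \uuu[m] = 0$. In the next lemma, $k \otimes_R -$ is viewed as an endofunctor of $\ttt_k$, obtained by first restricting to $\ttt$.

\begin{lemma}\label{lembounded}
For every compact $Z \in \ttt_k$ and every $m$, there is a triangle
$$F \lra k \otimes_R Z \lra Z' \lra$$
with $F \in \uuu[m]$ and $Z'$ a finite extension of objects $Z[i]$ with $i \geq 0$. Consequently, all objects of $\uuu$ are right bounded.
\end{lemma}

\begin{proof}
Put $H = k \otimes_R k$. The object $k \otimes_R Z \in \ttt_H$ is the base change of $Z$ along the second map $k \lra H$, so it is compact. Its $k$-module structure comes from the first map $k \lra H$. The base changes $H \otimes_k G$ of the $G \in \GGGG$ along this first map are compact generators of $\ttt_H$, so $k \otimes_R Z$ lies in the thick subcategory they generate. Since $\tau^{\leq -n}H \otimes_k G \in \uuu[n]$, there is a $c$ such that
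$$F = \tau^{\leq -n}H \otimes_H (k \otimes_R Z) \in \uuu[n-c]$$
for all $n$. Further $\tau^{> -n}H$ is a finite extension of $H$-modules $k[i]$ with $i \geq 0$, and $k \otimes_H (k \otimes_R Z) = Z$. This gives the triangle.

In particular $k \otimes_R G \in \uuu$ for $G \in \GGGG$. So $\vvv = \{W \in \ttt \mid k \otimes_R W \in \uuu\}$ contains $\uuu$. It is closed under colimits and extensions, and $\bigcap_m \vvv[m] = 0$ by Lemma \ref{lemnak}.
\end{proof}

\subsection{Obstructions}

The following lemma is in the spirit of \cite{lowen} and \cite[\S 16.2]{SAG}. Let $B'$ be a thickening which is a commutative dg algebra of finite length over $R$, concentrated in degrees $\leq 0$, with a strict augmentation $B' \lra k$. Let $M \subseteq B'$ be a dg ideal which is contained in, and annihilated by, the augmentation ideal. Put $B = B'/M$.

\begin{lemma}\label{lemobs}
To a lift $Y \in \ttt_B$ of $G \in \ttt_k$ one can associate a class
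$$o(Y) \in \Hom(G, M \otimes_k G[2]),$$
compatibly with $R$-linear colimit preserving functors. If $o(Y) = 0$ and $G$ is right bounded, then $G$ lifts to $B'$.
\end{lemma}

\begin{proof}
Replace $B$ by the quasi-isomorphic dg algebra $\cone(M \lra B')$. It surjects onto the trivial square zero extension $B'' = k \oplus M[1]$, and $B' = B \times_{B''} k$. Put $Y'' = B'' \otimes_B Y$. Restricting along $k \lra B''$, we obtain a triangle
$$M[1] \otimes_k G \lra Y'' \lra G \xrightarrow{\ o(Y)\ } M \otimes_k G[2]$$
in $\ttt_k$, which defines $o(Y)$.

Suppose $o(Y) = 0$. A section $G \lra Y''$ induces a map $B'' \otimes_k G \lra Y''$, which is an isomorphism by Lemma \ref{lemnak}. Put $W = Y \times_{Y''} G \in \ttt_{B'}$. Let $Q$, $Q''$ and $Q_k$ be the cones of
$$B \otimes_{B'} W \lra Y, \qquad B'' \otimes_{B'} W \lra Y'', \qquad k \otimes_{B'} W \lra G.$$
We have $B'' \otimes_B Q \cong Q'' \cong B'' \otimes_k Q_k$, whence $Q_k \cong k \otimes_B Q$. Both the sources and the targets of the three maps have fibre product $W$. So $Q \oplus Q_k \cong Q''$, and hence $Q \cong M[1] \otimes_k Q_k$ in $\ttt$.

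Let $\vvv$ witness that $G$ is right bounded. The objects $Y$ and $W$ are finite extensions of objects $G[i]$ with $i \geq 0$, so they lie in $\vvv$. Base change along morphisms of thickenings preserves the property of lying in $\vvv[m]$, since $\vvv[m]$ is closed under colimits. Thus $Q \in \vvv$. If $Q \in \vvv[m]$, then $Q_k \in \vvv[m]$ and so $Q \in \vvv[m+1]$. Therefore $Q = 0$ and $Q_k = 0$, and $W$ is a lift of $G$.
\end{proof}

\begin{proposition}\label{propthree}
Suppose $\ttt_k$ has a collection $\GGGG$ of compact generators satisfying \eqref{eqtame}, with $\Ext^i(G,G) = 0$ for $G \in \GGGG$ and $i \geq 3$. Then $\ttt$ is compactly generated.
\end{proposition}

\begin{proof}
Let $K$ be the Koszul algebra on generators of $\MMM$. Let $\mathfrak{k}$ be its augmentation ideal, which is nilpotent, and put $\mathfrak{a} = \tau^{\leq -1}K$. Then $K/\mathfrak{a} \lra k$ is a quasi-isomorphism. Each ideal $M = \mathfrak{k}^i\mathfrak{a}/\mathfrak{k}^{i+1}\mathfrak{a}$ of $K/\mathfrak{k}^{i+1}\mathfrak{a}$ is concentrated in degrees $\leq -1$, so the obstruction groups for $G \in \GGGG$ are sums of groups $\Ext^j(G,G)$ with $j \geq 3$. By Lemmas \ref{lembounded} and \ref{lemobs}, $G$ lifts to $K$. Since $K$ is perfect over $R$, Proposition \ref{proplift} applies.
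\end{proof}

\begin{corollary}\label{cordimtwo}
If $\ccc$ is a locally noetherian $k$-linear Grothendieck category of global dimension at most two, then $D(\ddd)$ is compactly generated for every flat $R$-deformation $\ddd$ of $\ccc$.
\end{corollary}

\begin{proof}
Acyclic complexes of injectives in $\ccc$ are contractible, so the noetherian objects are compact generators of $D(\ccc)$ by \cite[Proposition 2.3]{krause}. Apply Propositions \ref{propabelian} and \ref{propthree}.
\end{proof}

\subsection{Lifting local cohomology}\label{parkoszul}

Let $A$ be a commutative $\Q$-algebra, let $f = (f_1, \dots, f_n)$ be a sequence in $A$, and put $Z = V(f)$. The category $D_Z(A)$ of complexes with cohomology supported on $Z$ is compactly generated by the Koszul complex $K(f)$ \cite{BN}.

Let $\NNN_c$ be the free Lie algebra over $\Q$ on $x_1, \dots, x_n$, modulo the brackets of weight $> c$. It is finite dimensional, and its enveloping algebra $U_c$ maps to $A$ by $x_i \longmapsto f_i$. We use the following result \cite[Theorem 4.2]{LV2}: \emph{the complex $A \otimes_{U_c} \Q$ is perfect, and it generates the same thick subcategory of $D(A)$ as $K(f)$.}

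In \cite{LV2} this complex is lifted by mapping $U_c$ to a deformation of $A$. In our situation no such algebra is given. Instead we lift the local cohomology complex together with its $U_c$-action, letting $c$ grow to remove the obstructions.

\begin{proposition}\label{proplocal}
Suppose $k$ has characteristic zero and $\ttt_k \cong D_Z(A)$. Then $\ttt$ has a compact generator.
\end{proposition}

\begin{proof}
The ring $R$ contains $\Q$, and the equivalence is automatically $\Q$-linear. Let $\ttt^c$ be the $R$-linear category of right $U_c$-modules in $\ttt$. Write $f^m = (f_1^m, \dots, f_n^m)$ and consider
$$\Gamma = R\Gamma_Z(A) = \colim_m K(f^m)[-n].$$
Through $U_c \lra A$, it is an object of $\ttt^c_k$. Each $K(f^m)$ is a finite extension of copies of $K(f)$. So $\Gamma$ is right bounded by Lemma \ref{lembounded} with $\GGGG = \{K(f)\}$. It is then also right bounded with respect to $\ttt^c$, as one sees by taking the preimage of $\vvv$.

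We have $\RHom_A(\Gamma, \Gamma) = \RHom_A(\Gamma, A) = R\lim_m K(f^m)$. This has no cohomology in positive degrees, since the maps $A/(f^{m+1}) \lra A/(f^m)$ are surjective. As $A$ is commutative, the adjoint action of $\NNN_c$ on the endomorphism complex of $\Gamma$ is trivial. So the Chevalley-Eilenberg resolution gives
\begin{equation}\label{eqce}
\Ext^2_{\ttt^c_k}(\Gamma, \Gamma) = \bigoplus_{j \geq 2} \Hom_{\Q}\bigl(H_j(\NNN_c, \Q), \Ext_A^{2-j}(\Gamma, \Gamma)\bigr),
\end{equation}
naturally in $c$. Let $c' \geq c$ be at least the largest weight occurring in $\wedge^{\ast}\NNN_c$. In weights $\leq c'$, the homology of $\NNN_{c'}$ is that of the free Lie algebra, which vanishes in degrees $j \geq 2$. Thus $H_j(\NNN_{c'}, \Q) \lra H_j(\NNN_c, \Q)$ is zero for all $j \geq 2$, and the restriction $\ttt^c \lra \ttt^{c'}$ annihilates the group \eqref{eqce}.

Now factor $R \lra k$ into surjections with kernels of length one. By Lemma \ref{lemobs}, we can lift $\Gamma$ along these one at a time, increasing $c$ at each step. For some $c$ we obtain $\tilde{\Gamma} \in \ttt^c$ with $k \otimes_R \tilde{\Gamma} \cong \Gamma$ in $\ttt^c_k$. Then $\tilde{\Gamma} \otimes_{U_c} \Q \in \ttt$ is a lift of
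$$\Gamma \otimes_{U_c} \Q \cong \Gamma \otimes_A (A \otimes_{U_c} \Q) \cong A \otimes_{U_c} \Q,$$
which is a compact generator of $D_Z(A)$. We conclude by Proposition \ref{proplift}.
\end{proof}

\subsection{Deformed algebraic spaces}

We recall two facts about a quasi-compact quasi-separated algebraic space $X$, see \cite[Theorem 3.4.2.1]{SAG} and \cite[Derived Categories of Spaces]{stacks}. First, $\Dqc(X)$ has a perfect compact generator, and its self-extensions vanish in large degrees. Secondly, there are quasi-compact opens
$$\varnothing = X_0 \subseteq X_1 \subseteq \dots \subseteq X_t = X$$
and \'etale maps $\Spec(A_i) \lra X_i$ which are isomorphisms over the reduced closed subspaces $Z_i = X_i \setminus X_{i-1}$. The preimage of $Z_i$ is the zero set of finitely many elements of $A_i$, and pullback induces $D_{Z_i}(X_i) \cong D_{Z_i}(A_i)$.

\begin{theorem}\label{thmspace}
Let $X$ be a quasi-compact quasi-separated algebraic space over $k$ and let $\ttt$ be an $R$-linear category with $\ttt_k \cong \Dqc(X)$. Then $\ttt$ has a compact generator, and $W \in \ttt$ is compact if and only if $k \otimes_R W$ is.
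\end{theorem}

\begin{proof}
The last claim is Lemma \ref{lemnak}. By Theorem \ref{thmp} we may assume that $k$ has characteristic zero. We use induction on $t$, the case $t = 0$ being trivial. Put $U = X_{t-1}$ and $Z = Z_t$. Since $R\Gamma_Z$ preserves direct sums, compact objects of $D_Z(X)$ are compact in $\Dqc(X)$.

We claim that the endofunctor $k \otimes_R -$ of $\ttt_k$ preserves $D_Z(X)$. It suffices to consider a compact generator $K$ of $D_Z(X)$. Apply Lemma \ref{lembounded}, with $\GGGG$ consisting of a perfect generator of $\Dqc(X)$. For every $m$, it shows that $(k \otimes_R K)|_U \cong F|_U$ for some $F \in \uuu[m]$. The cohomology sheaves of the objects of $\uuu$ vanish above a fixed degree. So $(k \otimes_R K)|_U = 0$, as claimed.

Put $\ttt' = \{W \in \ttt \mid k \otimes_R W \in D_Z(X)\}$. This is an $R$-linear localizing subcategory, and $D_Z(X) \subseteq \ttt'_k$ by the claim. The reverse inclusion holds because any $Y \in \ttt_k$ equals $k \otimes_{k \otimes_R k} (k \otimes_R Y)$, and hence lies in the localizing subcategory generated by $k \otimes_R Y$. Base change commutes with quotients, so
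$$\ttt'_k \cong D_Z(A_t), \qquad (\ttt/\ttt')_k \cong \Dqc(U).$$
By Proposition \ref{proplocal}, $\ttt'$ has a compact generator $W'$. It is compact in $\ttt$ by Lemma \ref{lemnak}. By induction, $\ttt/\ttt'$ has a compact generator $E$. Proposition \ref{propglue} provides a compact $W'' \in \ttt$ with image $E \oplus E[1]$. Then $W' \oplus W''$ is a compact generator of $\ttt$.
\end{proof}

\begin{corollary}\label{corscheme}
Let $X$ be a quasi-compact $k$-scheme with affine diagonal. For every flat $R$-deformation $\ddd$ of $\Qch(X)$, the category $D(\ddd)$ has a compact generator.
\end{corollary}

\begin{proof}
Choose a cover by $n$ affine opens. Their intersections are affine, and the direct image functors from these are exact and preserve products and injectives. Since products are exact on affine schemes, the \v{C}ech resolution shows that $R^i\prod = 0$ on $\Qch(X)$ for $i \geq n$. Further $D(\Qch(X)) \cong \Dqc(X)$, see \cite{BN} and \cite[Derived Categories of Schemes]{stacks}. So the claim follows from Proposition \ref{propabelian} and Theorem \ref{thmspace}.
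\end{proof}

\end{document}
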